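# One-cycles on generic hypersurfaces of degree $2n-3$ and their lines

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a generic complex hypersurface of degree $d=2n-3$ in $\mathbb P^n$. It contains finitely many lines, and their number $\nu$ is the top Chern class of $S^dU^*$ on the Grassmannian $G(2,n+1)$. How much of the group of one-cycles of $X$ do these lines account for? In this paper we answer this question, for large $n$, at the level of the cohomology classes that cycles acquire when $X$ moves.

Let $B$ be the space of smooth hypersurfaces of degree $d$. Let $T$ be a smooth irreducible variety with a dominant morphism to $B$, let $L=\mathbb C(T)$, and let $X_T\subset \mathbb P^n\times T$ be the induced family. A family of one-cycles has codimension $n-2$ in $X_T$. It therefore has a class in
$$
H(L)=\varinjlim_{T'}\ \operatorname{coker}\big(H^{2n-4}(\mathbb P^n\times T',\mathbb Q)\to H^{2n-4}(X_{T'},\mathbb Q)\big),
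$$
where $T'$ runs over the dense open subsets of $T$.

For hypersurfaces of degree at least $2n-2$ the corresponding group is zero. This is Nori's connectivity theorem [No], in the effective form due to Nagel [Na] and Voisin [V]. For $n=4$ it goes back to Green [G] and Voisin. In degree $2n-3$ the vanishing fails because of the lines, as was shown by Griffiths [Gr] for $n=4$ and by Voisin [V] in general. For the quintic threefold it fails without bound: by Clemens's theorem [C], the dimension of $H(L)$ becomes arbitrarily large as $L$ grows.

As far as we know, for no $n\ge5$ had this group been determined, or even shown to have bounded dimension. Our main result is the following.

**Theorem 5.1.** *Let $n\ge 2400$ and $d=2n-3$. Let $C_1,\dots,C_c\subset X_T$ be the subvarieties swept out by the monodromy orbits of lines. Then their classes span $H(L)$, and the only relation among them is $[C_1]+\dots+[C_c]=0$. In particular, $\dim H(L)\le \nu-1$ for every $T$.*

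**Corollary 5.2.** *Under the same hypotheses, for every cycle $Z$ of codimension $n-2$ on $X_T$ there are unique rational numbers $r_i$ such that $Z-\sum r_iC_i$ is rationally homologous to zero over a dense open subset of $T$.*

Thus the first failure of Nori's theorem is caused by the lines and by nothing else, and the unbounded growth found by Clemens does not occur. The conjectures of Hodge and of Bloch and Beilinson would turn Corollary 5.2 into the statement that the lines form a basis of $CH_1(X)\otimes\mathbb Q$ for very general $X$. We do not prove that statement.

The proof treats $H(L)$ as a Galois representation. Put $V=H^0(\mathbb P^n,\mathcal O(1))$ and $S=\operatorname{Sym}V$, and write $A$ for the affine space $S_d$. Let $Y\subset A^*$ be the variety of functionals that factor through restriction to some line. In sections 2 and 3 we show that, for $n\ge5$, every irreducible representation occurring in $H(L)$ has Fourier transform supported on $Y$. This is the step that does not apply to the quintic.

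Our second result classifies these representations.

**Theorem 4.1.** *Let $n\ge2400$. Let $\rho$ be an irreducible local system with finite monodromy on a dense open subset of $A$, which is $GL(V)$-equivariant and is pulled back from $\mathbb P(A)$. If the Fourier transform of its intermediate extension is supported on $Y$, then $\rho$ occurs in the permutation representation on the lines.*

The reason is easiest to see over a finite field. There the trace of Frobenius on $\rho$ at a form $F$ is essentially a sum, over all lines $\ell$, of nearly independent terms that depend only on $F|_\ell$. Either the lines contained in $F=0$ contribute to this sum, or its moments are Gaussian. The second alternative is impossible for a finite group.

Theorem 5.1 is proved in section 5. The bound on $n$ comes only from section 4, and we have not optimized it.

The Koszul calculation in section 2 follows the method of Green, Voisin and Nori. The use of moments to control monodromy is due to Larsen and Katz [K]. We use a theorem of Guralnick and Tiep [GT] that depends on the classification of finite simple groups.

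## 2. The differential equations of a primitive class

From now on $n\ge5$, and we put
$$k=n-2,\qquad s=n-3,\qquad a=n-4,\qquad K=\mathbb C(B).$$
Thus $K_X=\mathcal O(a)$. The Fourier transform of a conic perverse sheaf on $A$ means its Fourier–Sato transform. For regular holonomic monodromic $\mathcal D$-modules, this corresponds to the usual Fourier transform over the Weyl algebra [B].

**Theorem 2.1.**

1. *Every class in $H(L)$ is represented, over some $T'$, by a class of weight $2k$ and type $(k,k)$.*
2. *After a finite extension of $L$, every class in $H(L)$ comes from $H(L_0)$ for some finite extension $L_0$ of $K$.*
3. *Let $L/K$ be finite and Galois, and let $\rho$ be an irreducible constituent of $H(L)\otimes\mathbb C$. Then the corresponding local system on an open subset of $A$ is $GL(V)$-equivariant, and the Fourier transform of its intermediate extension is supported on $Y$.*

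We need two lemmas. Let $M_e$ be the kernel of $S_e\otimes\mathcal O\to\mathcal O(e)$ on $\mathbb P^n$. It is $1$-regular. Recall that regularity of vector bundles on $\mathbb P^n$ is subadditive under tensor products.

Let $E_{j,i}$ be the homology of the Koszul complex
$$
\Lambda^{j+1}S_d\otimes S_{a+(i-1)d}\xrightarrow{\ \kappa\ }\Lambda^{j}S_d\otimes S_{a+id}\xrightarrow{\ \kappa\ }\Lambda^{j-1}S_d\otimes S_{a+(i+1)d}.
$$
Define $E_{j,i}(R)$ in the same way, with the second factors taken in the Jacobian ring $R$ of a smooth form. Scalars are extended to the field of definition of that form when necessary.

**Lemma 2.2.** *Let $j\le s$ and $i\ge1$. Then $E_{j,i}$ and $E_{j,i}(R)$ vanish unless $(j,i)=(s,1)$, and $E_{s,1}\to E_{s,1}(R)$ is surjective.*

*Proof of Lemma 2.2.* For $m\ge d$, the Koszul homology at $\Lambda^jS_d\otimes S_m$ is $H^1(\Lambda^{j+1}M_d(m-d))$. By regularity it vanishes if $m\ge j+d$.

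Resolve $R$ by the Koszul complex on the partial derivatives. This filters $E_{j,i}(R)$. The piece of index $c\ge0$ is a subquotient of a sum of copies of the homology at $\Lambda^{j-c}S_d\otimes S_{a+id+c}$, and the piece of index $0$ is the image of $E_{j,i}$. Since $a=s-1$, the inequality $a+id+c\ge j-c+d$ fails only for $(j,i,c)=(s,1,0)$. ∎

We next describe $H(L)$ by differential forms. Let $\tilde L=L\cdot\mathbb C(A)$ be the function field of the cone over $T$. It is purely transcendental over $L$, so $H(L)\to H(\tilde L)$ is injective.

Choose a transcendence basis $t_1,\dots,t_b$ of $L/K$. The constant vector fields on $A$ and the $\partial/\partial t_i$ span a space $D=S_d\oplus\mathbb C^b$ of commuting derivations. A basis of $D$ is an $\tilde L$-basis of all derivations of $\tilde L$. Let $D$ act on $S$, with $S_d$ acting by multiplication and $\mathbb C^b$ by zero. Replacing $\Lambda^\bullet S_d$ by $\Lambda^\bullet D$ tensors the Koszul homology with $\Lambda^\bullet\mathbb C^b$. Hence Lemma 2.2 remains true, with the same $E_{s,1}$.

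Let $F$ be the generic form, and let $\mathcal H$ be the primitive de Rham cohomology of $F=0$ over $\tilde L$. Write $P_i=\operatorname{Fil}^{n-1-i}\mathcal H$. For $G\in S_{a+id}$ put
$$
r(G)=(-1)^i\,i!\,\operatorname{Res}\frac{G\,\Omega}{F^{i+1}} .
$$
By [Gr], $r$ identifies $R_{a+id}$ with $P_i/P_{i-1}$. Also $\nabla_\delta r(G)=r(\delta G)$ for $\delta\in D$.

Since $\mathcal H$ is self-dual, its de Rham complex is
$$
\mathcal C^j=\operatorname{Hom}_{\tilde L}(\Lambda^jD\otimes\mathcal H,\tilde L).
$$
Let $\partial_\alpha$ be a basis of $D$, and let $\iota_\alpha$ denote contraction with the dual basis. Then
$$
(d\theta)(rz)=\sum_\alpha\partial_\alpha\,\theta(r\iota_\alpha z)-\theta(r\kappa z).\tag{2.3}
$$

The Leray spectral sequence identifies $H(\tilde L)\otimes\mathbb C$ with $H^s(\mathcal C^\bullet)$. As in [No], a class in the step $\operatorname{Fil}^{s+i}$ of the Hodge filtration is represented by a closed $s$-form with values in $\operatorname{Fil}^i\mathcal H$. Equivalently, it is represented by a cocycle that vanishes on $\Lambda^sD\otimes P_{i-1}$. We then say that the cocycle vanishes on $P_{i-1}$.

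**Lemma 2.4.** *Let $\omega\in\mathcal C^s$ be a cocycle vanishing on $P_0$. The formula $u(z)=\omega(rz)$ defines a linear map $u:E_{s,1}\to\tilde L$ with the following properties.*

1. *If $u=0$, then $\omega$ is a coboundary.*
2. *For every Koszul cycle $z'\in\Lambda^{s+1}D\otimes S_{a+d}$, we have $\sum_\alpha\partial_\alpha u(\iota_\alpha z')=0$. In particular $\partial u/\partial t_i=0$.*
3. *If $b=0$, then for $v\in\mathfrak{gl}(V)$,*
$$\partial_{vF}\,u(z)+u(vz)+\operatorname{tr}(v)\,u(z)=0.$$

*Proof of Lemma 2.4.* Suppose a cocycle vanishes on $P_{i-1}$. It induces a functional on $\Lambda^sD\otimes R_{a+id}$, and by (2.3) this functional kills the Koszul boundaries. Taking $i=1$ shows that $u$ is well defined.

(1) If the functional kills all Koszul cycles, it factors through $\kappa$. There is then a cochain $\theta\in\mathcal C^{s-1}$, vanishing on $P_i$, such that adding $d\theta$ makes the cocycle vanish on $P_i$. By Lemma 2.2, this applies for $i=1$ when $u=0$, and it always applies for $i\ge2$. Since $P_{n-1}=\mathcal H$, the assertion follows.

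(2) The first statement is (2.3). For the second, take $z'=\partial/\partial t_i\wedge z$ with $z\in\Lambda^sS_d\otimes S_{a+d}$ a cycle. The contractions of $z$ are boundaries, because $E_{s-1,1}=0$. The only remaining term is $\partial u(z)/\partial t_i$.

(3) The Lie derivative of $G\Omega/F^{i+1}$ along $v$ is exact. Hence
$$\nabla_{vF}\,r(G)=-r\big(vG+\operatorname{tr}(v)G\big).$$
Let $\theta$ be the contraction of $\omega$ with the vector field $\partial_{vF}$. Cartan's formula gives
$$
(d\theta)(rz)=\partial_{vF}\,\omega(rz)+\omega\big(r(vz+\operatorname{tr}(v)z)\big).
$$
Thus $\theta$ and $d\theta$ both vanish on $P_0$. By (2.3), $\theta\circ r$ kills the boundaries in $\Lambda^{s-1}S_d\otimes S_{a+d}$. It therefore kills all cycles there, since $E_{s-1,1}=0$. Applying (2.3) once more, we get $(d\theta)(rz)=0$ for every cycle $z\in\Lambda^sS_d\otimes S_{a+d}$. ∎

*Proof of Theorem 2.1.* (1) A class in $\operatorname{Fil}^{k+1}$ has a representative vanishing on $P_1$. Then $u=0$, so the class vanishes on a smaller open set. On the other hand, $X_{T'}$ is smooth, so the weights of $H^{2k}(X_{T'})$ are at least $2k$. By strictness and Hodge symmetry, only the type $(k,k)$ survives in the limit. In particular, Lemma 2.4 applies to every class.

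(2) Let $K'$ be the algebraic closure of $K$ in $L$. By Lemma 2.4(2), the values of $u$ lie in $K'\cdot\mathbb C(A)$. Consider the two pullbacks of the class to the fraction field of $L\otimes_{K'}L$. They have representatives with the same $u$, so they are equal by Lemma 2.4(1). Now specialize the second factor to a general closed point of the generic fiber of $T\to B$. This gives (2).

(3) Choose a nonzero $\rho$-isotypic class and a $\rho$-isotypic representative $\omega$ vanishing on $P_0$. Then $u\ne0$, and its values are $\rho$-isotypic elements of $\tilde L$.

Regard $u$ as an algebraic function from $A$ to $E_{s,1}^*$. By Lemma 2.4(3), its graph is invariant under $GL(V)$, which acts on $E_{s,1}^*$ with a twist by the determinant. Over an open subset of $A$, the graph is therefore an equivariant finite cover. Its permutation representation contains $\rho$. Since $GL(V)$ is connected, $\rho$ is equivariant.

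Let $\mathcal P=\operatorname{Sym}S_d=\mathbb C[A^*]$ be the ring of differential operators on $A$ with constant coefficients. By Lemma 2.4(2), $u$ extends to a $\mathcal P$-linear map to $\tilde L$ from the cokernel of
$$
E_{s+1,1}\otimes\mathcal P\to E_{s,1}\otimes\mathcal P,\qquad z'\mapsto\sum_\alpha\iota_\alpha z'\otimes\partial_\alpha .
$$
The fiber of this cokernel at $\lambda\in A^*$ is the cokernel of the contraction $\iota_\lambda$. Theorem 3.1 below shows that it is zero for $\lambda\notin Y$. Hence the values of $u$ are killed by a power of the ideal $I$ of $Y$.

The $\rho$-isotypic part of $\tilde L$ is a sum of copies of an irreducible connection over $\mathbb C(A)$. In this connection, the elements killed by a power of $I$ form a submodule over the Weyl algebra. We have just shown that this submodule is nonzero, so it contains the minimal extension. The Fourier transform of the minimal extension is therefore supported on $Y$. Since $H(L)$ is a rational representation, the argument applies to the dual of $\rho$ as well. ∎

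## 3. A surjectivity in Koszul homology

Put $W=S_{d-1}$. A functional $\lambda\in A^*$ defines a bilinear form on $W\times V$, and $\lambda\in Y$ exactly when this form has rank at most two.

**Theorem 3.1.** *If $n\ge5$ and $\lambda\notin Y$, then $\iota_\lambda:E_{s+1,1}\to E_{s,1}$ is surjective.*

Up to sign, this map is the contraction
$$
H^1(\Lambda^{k+1}M_d(k-2))\to H^1(\Lambda^{k}M_d(k-2)).
$$
We first replace $M_d$ by the simpler bundle $\mathcal W=W\otimes M_1$, which maps onto it compatibly with $\iota_\lambda$.

**Lemma 3.2.** *The map $H^1(\Lambda^k\mathcal W(k-2))\to H^1(\Lambda^kM_d(k-2))$ is surjective. The natural algebra homomorphism $\Lambda^\bullet\mathcal W\to\bigoplus_j\Lambda^jW\otimes S^jM_1$ induces an isomorphism*
$$
H^1(\Lambda^k\mathcal W(k-2))\cong\Lambda^kW\otimes H^1(S^kM_1(k-2)).\tag{3.3}
$$

*Proof of Lemma 3.2.* The Koszul resolution of the ideal of a moving point gives an exact sequence
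$$
\cdots\to S_{d-2}\otimes\Lambda^2M_1\to S_{d-1}\otimes M_1\to M_d\to0 .
$$
Each $\Lambda^jM_1=\Omega^j(j)$ is $1$-regular. The $k$-th tensor power of this resolution therefore has $k$-regular terms $\mathcal F_i$. Thus $H^{1+i}(\mathcal F_i(k-2))=0$ for $i\ge1$, and $H^1(\mathcal W^{\otimes k}(k-2))$ maps onto $H^1(M_d^{\otimes k}(k-2))$. Taking alternating parts gives the first assertion.

For the second, decompose $\Lambda^k(W\otimes M_1)$ by Cauchy's formula. Every Schur functor of $M_1$ that occurs, except $S^kM_1$, is a summand of a tensor product of at most $k-1$ exterior powers. It is therefore $(k-1)$-regular, and its twist by $k-2$ has no $H^1$. ∎

We now write down generators. Regard $\mathcal W$ as a subbundle of $W\otimes V\otimes\mathcal O$, and write $[gx]$ for $g\otimes x$. Fix independent $x,y\in V$, and let $e$ generate $H^1(M_1(-1))=H^1(\Omega^1)$. For $g\in W$ put
$$
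\sigma(g)=y[gx]-x[gy]\in H^0(\mathcal W(1)),\qquad e(g)=g\otimes e\in H^1(\mathcal W(-1)),
$$
and let
$$
\xi(g_1,\dots,g_k)=\sigma(g_1)\cdots\sigma(g_{k-1})\,e(g_k)\in H^1(\Lambda^k\mathcal W(k-2)).\tag{3.4}
$$

Under (3.3), this class is $g_1\wedge\dots\wedge g_k\otimes(x\wedge y)^{k-1}e$, up to sign. The last factor is nonzero. Indeed, restrict it to a line $\ell$ on which $x,y$ are coordinates and apply $M_1|_\ell\to\Omega^1_\ell(1)$. The result generates $H^1(\mathcal O_\ell(-2))$.

By Bott's theorem, $H^1(S^kM_1(k-2))$ is an irreducible representation of $GL(V)$. Hence the classes (3.4) span as $x,y$ and the $g_i$ vary.

*Proof of Theorem 3.1.* Fix $x,y$, and let
$$W_0=\{g\in W\mid\lambda(gx)=\lambda(gy)=0\}.$$
Since $\lambda$ has rank at least three, there is $z\in V$ such that $g\mapsto\lambda(gz)$ is nonzero on $W_0$. The elements $g\in W_0$ with $\lambda(gz)=1$ span $W_0$. Moreover, $W_0$ has codimension at most two and $k\ge3$, so
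$$\Lambda^kW=W_0\wedge\Lambda^{k-1}W.$$
It is thus enough to lift $\xi(g,g_2,\dots,g_k)$ for such a $g$.

Consider
$$
\tau=x[gy][gz]+y[gz][gx]+z[gx][gy]\in H^0(\Lambda^2\mathcal W(1)).
$$
We have $\iota_\lambda\tau=\sigma(g)$. Since $\iota_\lambda$ is a derivation,
$$
\iota_\lambda\big(\tau\,\sigma(g_2)\cdots\sigma(g_{k-1})\,e(g_k)\big)=\xi(g,g_2,\dots,g_k)+\tau\,\eta
$$
for some class $\eta$. The homomorphism in Lemma 3.2 kills $\tau$, because $g\wedge g=0$. Hence $\tau\eta=0$ by (3.3). This proves Theorem 3.1 and completes the proof of Theorem 2.1. ∎

## 4. Finite monodromy and Fourier transforms supported on lines

We now prove Theorem 4.1. Let $\mathcal K$ be the intermediate extension of $\rho$ to $A$, and let $\widehat{\mathcal K}$ be its Fourier transform. This is a simple equivariant perverse sheaf, so its support $\Sigma\subset Y$ is irreducible and $GL(V)$-invariant.

We assume that $\rho$ does not occur in the permutation representation on the lines, and we derive a contradiction. In particular, $\rho$ is nontrivial.

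For $\lambda\in A^*$ and $G\in S_{d-2}$, define a symmetric form on $V$ by
$$b_{\lambda,G}(x,y)=\lambda(Gxy).$$
If $\lambda$ factors through a line $\ell$, this is a form on $H^0(\mathcal O_\ell(1))$. Call such a $\lambda$ *full* if every symmetric form on $H^0(\mathcal O_\ell(1))$ arises in this way. A full functional determines its line.

By Sylvester's theorem on binary forms, the elements of $Y$ that are not full form a closed set consisting of four orbits. They are the orbits of
$$0,\qquad v^d,\qquad v^{d-1}w,\qquad v^d+w^d,$$
with $v,w\in V^*$ independent. We deal with these first.

**Lemma 4.2.** *The general point of $\Sigma$ is full.*

*Proof of Lemma 4.2.* If $\Sigma=0$, then $\rho$ is trivial.

Suppose that $\Sigma$ is the closure of the orbit of $v^{d-1}w$. The stabilizer is connected, so $\widehat{\mathcal K}$ is the intersection complex of $\Sigma$. Now $\Sigma$ is resolved by the vector bundle on $\mathbb P^n$ whose fiber at a point is the annihilator of the forms singular there. By the decomposition theorem, $\widehat{\mathcal K}$ is a summand of the direct image from this bundle. Fourier transformation exchanges a subbundle with its annihilator. So $\mathcal K$ would be supported on the discriminant, which is false.

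In the remaining two cases, consider the homogeneous maps $v\mapsto v^d$ and $(v,w)\mapsto v^d+w^d$. The stabilizers of a vector and of an independent pair are connected. Hence $\widehat{\mathcal K}$ is a constituent of the perverse cohomology of the direct image, with compact supports, of the constant sheaf under one of these maps.

Transform back and restrict to the smooth forms. We find that $\rho$ is a constituent of $\mathcal G$ or of $\mathcal G\otimes\mathcal G$, where $\mathcal G$ is the middle cohomology of the Milnor fiber $F=1$. Here
$$\mathcal G=\bigoplus_{\zeta^d=1}\mathcal G_\zeta,$$
where $\mathcal G_1$ is the primitive cohomology of $X$ and the other summands are the eigenspaces for the cyclic cover $y^d=F$.

We use the following facts ([D2, 4.4] for $\zeta=1$, and [CT] for $\zeta\ne1$).

- A meridian of the discriminant acts on $\mathcal G_\zeta$ as a pseudo-reflection.
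- The monodromy of $\mathcal G_\zeta$ is either finite, or the identity component of its Zariski closure acts irreducibly.

The finite case does not occur here, since the Hodge filtration of $\mathcal G_\zeta$ varies. So $\rho$ is not a constituent of $\mathcal G$. If it is a constituent of $\mathcal G_\zeta\otimes\mathcal G_{\zeta'}$, it lies in the invariants of the identity component. By Schur's lemma, $\rho$ then has rank one and
$$\mathcal G_{\zeta'}\cong\mathcal G_\zeta^*\otimes\rho .$$
These eigenspaces have rank greater than two. Comparing the eigenvalues of a meridian therefore shows that it acts trivially on $\rho$. The meridians generate the fundamental group, so $\rho$ is trivial, a contradiction. ∎

The next lemma says that linear relations among full functionals are rare. It holds over any algebraically closed field of characteristic different from two.

**Lemma 4.3.** *Let $\ell_1,\dots,\ell_j$ be distinct lines, with $1\le j\le d$, spanning a vector space of dimension $w$. Consider relations $\sum\mu_i=0$ in $A^*$, where $\mu_i$ factors through $\ell_i$.*

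1. *The space of such relations has dimension at most $\binom j2$.*
2. *Let $j=j_1+j_2$. If there is a relation in which all the $\mu_i$ are nonzero and the first $j_1$ are full, then $w\le j_1+2j_2-1$.*

*Proof of Lemma 4.3.* (1) The functional $\mu_j$ kills all multiples of a product of $j-1$ linear forms that vanishes on $\ell_1,\dots,\ell_{j-1}$ but not on $\ell_j$. So it lies in a space of dimension $j-1$. Now use induction.

(2) For each $G$, give $\bigoplus_i H^0(\mathcal O_{\ell_i}(1))$ the form $\bigoplus_i b_{\mu_i,G}$. The image of $V$ is totally isotropic of dimension $w$. For general $G$ the form has rank at least $2j_1+j_2$. Hence $w\le j_1+\frac32j_2$, which suffices if $j_2>0$.

Suppose that $j_2=0$ and $w=j$. The discriminants $\Delta_i(G)=\det b_{\mu_i,G}$ are quadratic forms of rank three in $G$, so they are irreducible.

For $i\ne1$, the form $\Delta_i$ is not proportional to $\Delta_1$. Indeed, the forms $G$ vanishing on $\ell_i$ restrict to a subspace of codimension at most one on $\ell_1$. They give a space of dimension at least two of symmetric forms $b_{\mu_1,G}$, and these cannot all be degenerate.

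We can therefore choose $G$ so that the first block has rank one and all the others have rank two. The total form then has rank $2j-1$, and an isotropic subspace of dimension $j$ must contain its radical. This gives $x\in V$ that vanishes on $\ell_2,\dots,\ell_j$ but not on $\ell_1$. The relation now shows that $\mu_1(xS_{d-1})=0$. This contradicts the fullness of $\mu_1$. ∎

We now pass to finite fields. Choose a finite Galois cover of an invariant open set $A^\circ\subset A$ that trivializes both $\rho$ and the lines. Spread out this cover, $\mathcal K$, $\Sigma$ and the group actions, and specialize to a general closed point as in [BBD, 6.1]. We may assume that the arithmetic and geometric Galois groups of the cover both equal the original group.

The Deligne–Fourier transform of the specialized sheaf is simple and pure [KL], and its support is the specialization of $\Sigma$. To check the last point, note that $\mathcal K$ is equivariant under scaling. In either setting, the stalk of its transform at $\lambda\neq0$ therefore has Euler characteristic
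$$
\pm\big(\chi_c(\{\lambda=0\},\mathcal K)-\chi_c(\{\lambda=1\},\mathcal K)\big).
$$
This function is compatible with general specialization, and it determines the support of a simple perverse sheaf.

Let $\mathbb F_q$ run through the extensions of the residue field. All estimates below are for $q\to\infty$. Write $\langle\,\cdot\,\rangle$ for the average over $F\in A(\mathbb F_q)$. Let $t$ be the trace function of $\mathcal K$, normalized to equal the character of $\rho$ on $A^\circ$. For a nontrivial additive character $\psi$, put
$$
\hat t(\lambda)=\langle t(F)\psi(-\lambda F)\rangle,\qquad
t_0(F)=\sum_{\lambda\in\Sigma(\mathbb F_q)\ \mathrm{full}}\hat t(\lambda)\psi(\lambda F).
$$

Purity and the support condition for an intermediate extension give two bounds.

- On a stratum of $A\setminus A^\circ$ of codimension $c$, we have $t=O(q^{(c-1)/2})$.
- On a stratum of $\Sigma$ of dimension $e<\dim\Sigma$, we have $\hat t=O(q^{-(e+1)/2})$.

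Let $t^\circ$ be $t$ on $A^\circ$ and zero elsewhere. By Lemma 4.2 and Parseval's identity,
$$
\langle|t^\circ-t_0|^2\rangle=O(q^{-1}).\tag{4.4}
$$
Chebotarev's theorem then gives
$$\langle|t_0|^2\rangle\to1,\qquad\langle t_0^2\rangle\to\epsilon,$$
where $\epsilon=1$ if $\rho$ is self-dual and $\epsilon=0$ otherwise.

Group the full functionals according to their lines:
$$
t_0(F)=\sum_\ell N_\ell(F|_\ell).
$$
The functions $N_\ell$ are invariant under scaling, and $GL(V)(\mathbb F_q)$ permutes them transitively. Put $Q=q^{n-1}$. There are $(1+o(1))Q^2$ lines. Since $d+1=2n-2$, there are also exactly $Q^2$ binary forms of degree $d$. Hence
$$
\sum_f|N_\ell(f)|^2\to1,\tag{4.5}
$$
where $f$ runs over the binary forms on $\ell$.

**Lemma 4.6.** *We have $\max_f|N_\ell(f)|\to0$.*

*Proof of Lemma 4.6.* For $f\ne0$, invariance under scaling and (4.5) give $|N_\ell(f)|^2=O(q^{-1})$.

For $f=0$, let $m(F)$ be the number of $\mathbb F_q$-lines on which $F$ vanishes. Then
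$$
\langle t_0m\rangle=Q^{-2}\sum_\ell N_\ell(0)=(1+o(1))N_\ell(0).
$$
The average $\langle m^2\rangle$ is bounded. Indeed, pairs of equal lines and pairs of skew lines each contribute $O(1)$, and pairs of distinct incident lines contribute $O(q^{3n-2-(2d+1)})=o(1)$. By (4.4), therefore, $\langle t_0m\rangle-\langle t^\circ m\rangle\to0$.

By Chebotarev's theorem, $\langle t^\circ m\rangle$ tends to the multiplicity of $\rho$ in the permutation representation on the lines. This is zero by assumption. ∎

**Lemma 4.7.** *For $1\le h\le20$, the average $\langle|t_0|^{2h}\rangle$ tends to $(2h-1)!!$ if $\epsilon=1$, and to $h!$ if $\epsilon=0$.*

*Proof of Lemma 4.7.* Expand $t_0^h\,\bar t_0^{\,h}$, and group together the factors belonging to the same line. We obtain a sum over the partitions of $\{1,\dots,2h\}$ and the assignments of distinct lines to the blocks.

For a block $\beta$, let $c_\beta(\mu)$ be the Fourier coefficients of the corresponding product of factors $N_\ell$ and $\overline{N_\ell}$. Here $\mu$ factors through the line of $\beta$. The average of one term is
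$$
\sum_{\sum\mu_\beta=0}\ \prod_\beta c_\beta(\mu_\beta).
$$
By (4.5) and Lemma 4.6, we have the following uniform bounds.

- If $|\beta|=1$, then $c_\beta=O(Q^{-1})$, and $c_\beta$ is supported on full functionals.
- If $|\beta|=2$, then $c_\beta=O(Q^{-2})$.
- If $|\beta|\ge3$, then $c_\beta=o(Q^{-2})$.

A block with $\mu_\beta=0$ has at least two elements. Summing over its line costs a factor $O(1)$.

Suppose that $j>0$ blocks have $\mu_\beta\ne0$. Let $j_1$ of them be singletons, and put $j_2=j-j_1$. The number of configurations of their lines with span of dimension $w$ is
$$O\big(q^{\,w(n+1-w)+2j(w-2)}\big).$$
By Lemma 4.3, these terms contribute $O(q^\gamma)$, where
$$
\begin{aligned}
\gamma&=w(n+1-w)+2j(w-2)+\tbinom j2-(j_1+2j_2)(n-1)\\
&\le-(n-1)+(w-2)(2j-w)+\tbinom j2\\
&\le-(n-1)+(j-1)^2+\tbinom j2 .
\end{aligned}
$$
Since $j\le40$, we have $\gamma\le 2302-n<0$.

Thus only the terms with all $\mu_\beta=0$ survive, and among them only the partitions into pairs. A pair contributes $1$ in the limit if it joins a factor $t_0$ to a factor $\bar t_0$. It contributes $\epsilon$ otherwise. Counting the pairings proves the lemma. ∎

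*Proof of Theorem 4.1.* Let $\Gamma\subset GL_N(\mathbb C)$ be the image of $\rho$, and let $\chi$ be its character. For a reductive subgroup $\Gamma'\subset GL_N(\mathbb C)$, write
$$M_{2h}(\Gamma')=\dim\operatorname{End}_{\Gamma'}\big((\mathbb C^N)^{\otimes h}\big).$$
For the finite group $\Gamma$, this is the average of $|\chi|^{2h}$.

The function $t^\circ$ is bounded. By (4.4) and Lemma 4.7, $t^\circ-t_0$ tends to zero in $L^2$ and is bounded in $L^{40}$. Hence it tends to zero in $L^{38}$. By Chebotarev's theorem, $M_{2h}(\Gamma)$ has the value given in Lemma 4.7 for all $h\le19$.

Since $|\chi|\le N$, we have $M_{38}(\Gamma)\le N^2M_{36}(\Gamma)$. Thus $N\ge7$ if $\epsilon=1$, and $N\ge5$ if $\epsilon=0$.

Let $\mathbf G$ be $GL_N$ if $\epsilon=0$. If $\epsilon=1$, let it be the orthogonal or symplectic group of the invariant form; in the symplectic case $N\ge8$. In these dimensions, classical invariant theory gives $M_8(\mathbf G)=24$ for $GL_N$ and $M_8(\mathbf G)=105$ for the other two groups. Hence
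$$M_8(\Gamma)=M_8(\mathbf G).$$

The theorem of Guralnick and Tiep [GT, Theorem 1.4] states the following. Let $N\ge5$, let $\mathbf G$ be $GL_N$, $O_N$ or $Sp_N$, and let $\Gamma\subset\mathbf G$ be a closed subgroup with reductive identity component and $M_8(\Gamma)=M_8(\mathbf G)$. Then either $\Gamma\supset[\mathbf G,\mathbf G]$, or $\mathbf G=Sp_6$ and $\Gamma=2J_2$.

The first alternative is impossible because $\Gamma$ is finite. The second is excluded by the bound on $N$. This contradiction proves Theorem 4.1. ∎

## 5. The lines span $H(L)$

It remains to compute multiplicities. We use two facts about a generic hypersurface of degree $2n-3$.

- Every line on it has normal bundle $\mathcal O(-1)^{\oplus k}$; see [W, Lemma 4.5 and the remarks following it].
- For $n\ge4$, the Galois group of the lines is the full symmetric group [H].

Let $h$ now denote the hyperplane class.

**Lemma 5.3.** *If a cycle $Z$ of codimension $k$ on $X_T$ has class zero in $H(L)$, then its class is a rational multiple of $h^k$ over a dense open subset of $T$.*

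*Proof of Lemma 5.3.* After shrinking $T$, write $[Z]=\sum_j\alpha_jh^{k-j}$ with $\alpha_j\in H^{2j}(T,\mathbb Q)$. Let $\pi:X_T\to T$ be the projection. We may assume that the divisor class $\pi_*h^n$ is zero. Then
$$\pi_*(h^{j+1}[Z])=d\,\alpha_j .$$
So each $\alpha_j$ is algebraic. For $j>0$ it vanishes on a dense open subset. ∎

Let $J\subset G(2,n+1)\times\mathbb P(A)$ be the variety of pairs $(\ell,X)$ with $\ell\subset X$. Put $K_1=\mathbb C(J)$, and let $C\subset X_J$ be the universal line.

**Lemma 5.4.** *We have $H(K)=0$, and $H(K_1)$ is spanned by $[C]$.*

*Proof of Lemma 5.4.* By Theorem 2.1(1), a class in $H(K_1)$ is represented by a class of lowest weight on a smooth open subset of the projective variety $X_J$. It extends to a smooth compactification dominating $X_J$ [D1]. Hence it extends to a homology class on $X_J$ of codimension $k$.

The complement $X_J\setminus C$ is a projective bundle over the variety of pairs $(\ell,x)$ with $x\notin\ell$. That variety is an affine bundle over the variety of pairs consisting of a line and a plane containing it. So the cohomology of $X_J\setminus C$ is generated by classes from $J\times\mathbb P^n$.

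After subtracting such a class, our homology class comes from $C$. Since $C$ is irreducible of codimension $k$, it is a multiple of $[C]$.

The universal hypersurface over $\mathbb P(A)$ is a projective bundle over $\mathbb P^n$. The same argument therefore gives $H(K)=0$. ∎

The next lemma is the non-vanishing mentioned in the introduction. We include a proof using the classes (3.4).

**Lemma 5.5.** *The class $[C]$ is nonzero in $H(K_1)$.*

*Proof of Lemma 5.5.* Suppose it is zero. Work over a small open subset $T$ of the cone over $J$, chosen to be étale over $A$. By Lemma 5.3, $[C]$ is a multiple of $h^k$. By degeneration of the logarithmic Hodge spectral sequence [D1], the same relation holds in $H^k(X_T,\Omega^k_{X_T})$.

On a fiber $X$, the relative tangent bundle of $X_T\to\mathbb P^n$ is $M_d|_X$. Consider the image of the relation in
$$H^k(X,\Lambda^kM_d^*)=H^1(X,\Lambda^kM_d(a))^* .$$
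The class $h^k$ maps to zero, because it comes from $\mathbb P^n$. The class $[C]$ maps to the functional
$$
H^1(X,\Lambda^kM_d(a))\to H^1(\ell,\Lambda^kN_{\ell/X}(a))=H^1(\ell,K_\ell)
$$
induced by the natural map $M_d|_\ell\to N_{\ell/X}$. It is enough to show that this functional is nonzero.

The projection $C\to\mathbb P^n$ is a submersion, by homogeneity. So $M_d|_\ell\to N_{\ell/X}$ is surjective. The kernel of $M_1|_\ell\to\mathcal O_\ell(-1)$ is a trivial bundle, and it has no nonzero map to $N_{\ell/X}=\mathcal O(-1)^{\oplus k}$. Hence $\mathcal W|_\ell\to N_{\ell/X}$ factors through a surjection
$$W\otimes\mathcal O_\ell(-1)\to N_{\ell/X}.$$
Choose $g_1,\dots,g_k\in W$ on whose span this is an isomorphism, and choose $x,y$ to be coordinates on $\ell$. Then $\xi(g_1,\dots,g_k)$ maps to a generator of $H^1(\ell,K_\ell)$. ∎

*Proof of Theorem 5.1.* First let $L/K$ be a finite Galois extension containing $K_1$. The permutation representation on the lines is the sum of the trivial representation and an irreducible representation of dimension $\nu-1$. By Theorems 2.1 and 4.1, these are the only possible constituents of $H(L)\otimes\mathbb C$.

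For any intermediate field $L'$, the transfer identifies $H(L')$ with the invariants of $\operatorname{Gal}(L/L')$ in $H(L)$. Since $H(K)=0$, the trivial representation does not occur. The other representation has a one-dimensional space of invariants under the stabilizer of a line. Its multiplicity is therefore $\dim H(K_1)$, which is one by Lemmas 5.4 and 5.5. So the $\nu$ lines span $H(L)$, and their sum is the only relation.

Now let $L$ be arbitrary. By Theorem 2.1(2) and the case just proved, every class in $H(L)$ becomes a combination of lines over a finite extension of $L$. Taking the trace expresses it in terms of the $[C_i]$.

Finally, pullback along a dominant morphism is injective on the groups $H$, as one sees by restricting to a general multisection and taking the trace. Hence there are no further relations. ∎

*Proof of Corollary 5.2.* By Lemma 5.3 and a comparison of degrees, $\sum[C_i]=(\nu/d)\,h^k$ over a dense open subset of $T$. Existence now follows from Theorem 5.1 and Lemma 5.3. For uniqueness, suppose $\sum r_iC_i$ is homologous to zero. The $r_i$ are all equal by Theorem 5.1, and they vanish because the degree on a fiber is zero. ∎

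**Question.** Does Theorem 5.1 hold for every $n\ge5$?

Sections 2, 3 and the lemmas of this section are valid in that range. A positive answer would follow from Theorem 4.1 for $5\le n<2400$, which we have not proved.

## References

[BBD] A. Beilinson, J. Bernstein and P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[B] J.-L. Brylinski, *Transformations canoniques, dualité projective, théorie de Lefschetz, transformations de Fourier et sommes trigonométriques*, Astérisque 140–141 (1986).

[CT] J. Carlson and D. Toledo, *Discriminant complements and kernels of monodromy representations*, Duke Math. J. 97 (1999).

[C] H. Clemens, *Homological equivalence, modulo algebraic equivalence, is not finitely generated*, Publ. Math. IHÉS 58 (1983).

[D1] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[D2] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

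[G] M. Green, *Griffiths' infinitesimal invariant and the Abel–Jacobi map*, J. Differential Geom. 29 (1989).

[Gr] P. Griffiths, *On the periods of certain rational integrals I, II*, Ann. of Math. 90 (1969).

[GT] R. Guralnick and P. H. Tiep, *Decompositions of small tensor powers and Larsen's conjecture*, Represent. Theory 9 (2005).

[H] J. Harris, *Galois groups of enumerative problems*, Duke Math. J. 46 (1979).

[K] N. Katz, *Moments, Monodromy, and Perversity*, Ann. of Math. Studies 159, Princeton, 2005.

[KL] N. Katz and G. Laumon, *Transformation de Fourier et majoration de sommes exponentielles*, Publ. Math. IHÉS 62 (1985).

[Na] J. Nagel, *Effective bounds for Hodge-theoretic connectivity*, J. Algebraic Geom. 11 (2002).

[No] M. Nori, *Algebraic cycles and Hodge theoretic connectivity*, Invent. Math. 111 (1993).

[V] C. Voisin, *Nori's connectivity theorem and higher Chow groups*, J. Inst. Math. Jussieu 1 (2002).

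[W] X. Wu, *Chern classes and degenerations of hypersurfaces and their lines*, arXiv:alg-geom/9205003.
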